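# Two Logarithms: Tight Barriers for Shaving Logs in Sequence Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abboud and Bringmann showed that shaving more than seven logarithmic factors from the classical dynamic programs on sequences would break the cubic barrier for Formula-SAT. The known algorithms shave at most two. We close this gap for running times stated in terms of both input lengths. Under their hypothesis, the optimal exponent of the logarithm is exactly 2 for regular expression matching, approximate string matching, LCS search, edit distance search, and the discrete Fréchet distance. For regular expressions this requires a faster algorithm, which we give. For two inputs of equal length we lower the barrier from seven to five logarithms, and extend it to edit distance and to LCS over a fixed alphabet.

## 1. Introduction

Masek and Paterson [MP] computed edit distance and the longest common subsequence (LCS) over a fixed alphabet in time $O(N^2/\log^2N)$. Can more logarithms be shaved? Abboud, Hansen, Vassilevska Williams and Williams [AHVW] showed that shaving a large constant number would imply new formula lower bounds. Abboud and Bringmann [AB] asked whether such barriers can be tight. They worked with the following assumption.

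**Cubic Hypothesis** [AB]. There is no $\delta>0$ for which satisfiability of De Morgan formulas with $n$ variables and size $n^{3+\delta}$ can be decided in time $O(2^n/n^\delta)$.

Below cubic size such algorithms exist [KRT, T15]. To my knowledge, the recent refutations of the Exponential Time Hypothesis (see [F]) leave this hypothesis open.

For LCS over growing alphabets, the discrete Fréchet distance, and regular expression matching, [AB] proved two statements:

- Time $O(N^2/\log^{7+\varepsilon}N)$ refutes the Cubic Hypothesis.
- Time $O(N^2/\log^{17+\varepsilon}N)$ implies that $\mathsf{E^{NP}}$ does not have cubic-size formulas.

I know of no later improvement. For edit distance their method does not get below exponent 20, and they left an efficient reduction as an open problem.

### Results

Each of the following problems has a long input of size $N$ and a short input of size $m\le N$. Alphabets are fixed unless stated otherwise. Ten letters suffice for all our reductions.

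- **(a) Regular expression matching.** Does an expression of size $m$ match a substring of a text of length $N$?
- **(b) Approximate string matching.** Is some substring of the text within edit distance $\theta$ of a pattern of length $m$?
- **(c) LCS search and edit distance search.** Given strings of total length $N$ and a query of length $m$, does one of the strings have LCS at least $\theta$ with the query, or, respectively, edit distance at most $\theta$ from it?
- **(d) Discrete Fréchet distance.** Are two planar curves with $N$ and $m$ vertices within distance $\theta$?

A problem *admits exponent $\lambda$* if it can be solved in time $O(Nm/\log^\lambda N+N\log^{O(1)}N)$.

Problems (b) and (c) admit exponent 2 by the method of [MP]. Problem (d) admits every exponent below 2 by the method of Agarwal et al. [ABKS], with the tables built for slabs of the short curve. See also Chan and Hair [CH]. For (a), the best previous bound is $O(Nm\log\log N/\log^{3/2}N+N)$, due to Bille and Thorup [BT]. We improve it.

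**Theorem 1.** Regular expression matching can be solved in time $O(Nm/\log^2N+N)$ over a fixed alphabet. Over any alphabet of word-sized letters it can be solved in time $O((Nm/\log^2N+N)\log\log N)$. The space is $O(N+mN^\gamma)$ for any fixed $\gamma>0$.

Our main result is the matching barrier.

**Theorem 2.** Let $0<\varepsilon\le1$ and $\delta=\varepsilon/3$.

1. If any of (a)–(d) admits exponent $2+\varepsilon$, then satisfiability of De Morgan formulas of size $n^{3+\delta}$ can be decided in time $O(2^n/n^\delta)$.
2. If any of them admits exponent $3+\varepsilon$, then $\mathsf{E^{NP}}$ does not have De Morgan formulas of size $O(n^{3+\delta})$.

**Corollary.** Under the Cubic Hypothesis, the supremum of the admissible exponents is exactly 2 for each of (a)–(d).

We also improve the barriers for inputs of equal length.

**Theorem 3.** For every $\eta>0$, satisfiability of a De Morgan formula with $n$ variables and size $s\le n^4$ reduces, in time $2^{n/2}n^{O(1)}$, to one instance of total length
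$$N=O\big(2^{n/2}\sqrt{ns}\;n^\eta\big)$$
of any of LCS, edit distance, discrete Fréchet distance, and regular expression matching. For any of these problems, time $O(N^2/\log^{5+\varepsilon}N)$ gives conclusion 1 of Theorem 2, and time $O(N^2/\log^{6+\varepsilon}N)$ gives conclusion 2.

The length in [AB] is $2^{n/2}s^{1+o(1)}$.

**What remains open.** The hard instances of Theorem 2 have $m=\operatorname{polylog}N$. In that range the plain LCS or edit distance of two strings is easy, taking time $\tilde O(N+m^2)$ (see [BK]). This is why we use the forms (b) and (c). For two strings of equal length, the gap between exponents 2 and 5 is not closed here.

**Idea of the proof.** Earlier reductions spend an $s\times s$ region of the dynamic programming table on one assignment. We evaluate a different assignment along each of many parallel diagonals, so that an assignment costs area about $s$. We also shrink the formula first, turning one formula of size $n^{3+\delta}$ into many formulas of size about $n^{1+\delta}$ on $O(\log n)$ variables. The long input lists these formulas, and the short input encodes all their assignments. The total area is about $2^nn^{1+\delta}$.

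## 2. Preliminaries

We use the model of [AB]. Sequence algorithms run on a word RAM with $\Theta(\log N)$-bit words and the standard Boolean, shift and arithmetic operations. In our reductions $\log N=\Theta(n)$, and we call a step on such words a *long step*. The Cubic Hypothesis refers to $\Theta(\log n)$-bit words, where a long step is charged $n^{1+o(1)}$ time. Algorithms are deterministic, although the consequences for satisfiability carry over to randomized ones.

A De Morgan formula is a binary tree of AND and OR gates whose leaves are literals or constants. Its size is its number of leaves. We use three known facts.

- **Shrinkage** [H, T14]. Take a formula of size $s$. Independently leave each variable free with probability $p$, and otherwise set it uniformly at random. The expected minimum formula size of the resulting function is $O(1+p^2s)$.
- **Balancing** [BB]. For fixed $\eta>0$, a formula of size $s$ can be converted in polynomial time into an equivalent one of size $O(s^{1+\eta})$ and depth $O(\log s)$.
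- **Weighted LCS** [ABV]. Give each letter a positive integer weight, and repeat each of its occurrences that many times. The LCS of the two resulting strings equals the maximum weight of a common subsequence of the originals.

We also use a standard tree partition.

**Lemma 4.** For any $r\ge1$, a rooted tree with $t$ nodes and at most two children per node can be partitioned in linear time into $O(1+t/r)$ connected clusters. Each cluster either is a single node, or has at most $r$ nodes and at most one child cluster.

*Proof.* Working upwards, mark a node when the unmarked component rooted at it exceeds $r$ nodes. This marks at most $t/r$ nodes. Also mark all their lowest common ancestors, which at most doubles the number. The clusters are the marked nodes and the remaining components. A component with two marked children would contain their lowest common ancestor, which is impossible. ∎

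## 3. Faster regular expression matching

Like [My, BT], we decompose Thompson's automaton, and like [BT] we read several letters at once. The improvement comes from tabulating reachability for pieces much larger than a word.

**Lemma 5.** Let a digraph $G$ have a tree decomposition with $t$ bags and maximum degree three. Suppose that adjacent bags share at most $\sigma=O(\log N)$ vertices, and that each bag has at most $\sigma$ designated inputs and $\sigma$ designated outputs. After $2^{O(\sigma)}\operatorname{poly}(|G|,t)$ preprocessing, we can find the outputs reachable from any given set of inputs in time $O(t)$. Both sets are represented by one bit vector per bag.

*Proof.* Call the given inputs sources. For adjacent bags $A,A'$, define the *message* from $A$ to $A'$ as the set of vertices of $A\cap A'$ reachable in $G$ from sources on $A$'s side of the tree edge. Every path from such a source to a vertex of $A'$ meets $A\cap A'$. So a vertex of $A'$ is reachable from those sources exactly when it is reachable from the message.

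Hence each outgoing message of a bag is determined by the bag's own sources and the messages from its other neighbours. Its reachable outputs are determined by its sources and all incoming messages. These are functions of at most $4\sigma$ bits, which we tabulate using the transitive closure of $G$. One upward and one downward sweep answer a query. ∎

**Proof of Theorem 1.** Use the version of Thompson's automaton with two states for each node of the parse tree. The transitions created at a node involve only its own states and those of its children. Add wildcard loops at the initial and final states, so that substring matching becomes acceptance.

*Decomposition.* If the parse tree has at most $\log^3N$ nodes, treat it as one *piece*. Otherwise use Lemma 4 to split it into $O(m/\log^3N)$ pieces of at most $\log^3N$ nodes. A piece owns the transitions created at its nodes. It shares at most six states, its *boundary*, with other pieces.

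Split each piece further into clusters of at most $\alpha\log N$ nodes, for a small constant $\alpha>0$. There are $O(1+m/\log N)$ clusters in total.

Cut the text into blocks of length $\ell=\lfloor\alpha\log N/\log\log N\rfloor$, or $\ell=\lfloor\alpha\log N\rfloor$ for a fixed alphabet. To *reduce* a block for a piece, replace all letters not occurring in the piece by one dummy letter. Each piece has $N^{O(\alpha)}$ possible reduced blocks.

*Preprocessing.* For each piece and each possible reduced block $u$, form the graph on pairs (state, time), with times $0,\dots,\ell$. Empty transitions preserve time, and transitions matching $u_i$ lead from time $i-1$ to time $i$.

The clusters give a tree decomposition of this graph in which adjacent bags share $O(\ell)$ vertices. The inputs of a bag are its vertices at time 0 and its copies of boundary states. The outputs are its vertices at time $\ell$ and its copies of boundary states. Apply Lemma 5 with $\sigma=O(\alpha\log N)$. Also store the reachability relation among the $O(\ell)$ boundary copies. All this takes time and space $mN^{O(\alpha)}$.

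*Processing a block.* We keep the current set of states as one bit vector per cluster. Reduce the block for every piece, and then do the following.

1. In each piece, use Lemma 5 to find the boundary copies reachable within the piece from the current states.
2. Starting from these, search the graph formed by all the stored boundary relations. This finds every boundary copy that is reachable in the whole automaton.
3. In each piece, use Lemma 5 again, with these boundary copies as additional sources.

Every path splits at boundary copies into paths within single pieces, so step 3 gives the correct states at time $\ell$.

Steps 1 and 3 cost $O(1+m/\log N)$. Step 2 is needed only when there are several pieces. It costs $O(\ell^2)$ per piece, hence $O(m/\log N)$. Reducing the block costs $O(\ell\log\log N)$ per piece by binary search, or $O(\ell)$ for a fixed alphabet. Process a final incomplete block naively. Summing over the $N/\ell$ blocks, with $\alpha$ small enough, gives the theorem. ∎

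## 4. From one large formula to many small ones

We need a constructive form of shrinkage. Similar statements underlie [KRT, T15], and the decomposition in the proof follows [IMZ, T14].

**Lemma 6.** Fix $0<\eta<1$, and let $4\le k\le n$. Given a formula $F$ of size $s\le n^4$ on $n$ variables, we can list $2^{n-k}$ formulas on $k$ variables such that $F$ is satisfiable exactly when one of them is. Each has size at most $s$, and their average size is $O(1+s(k/n)^{2-\eta})$. The time is $2^{n-k}n^{O(1)}$.

*Proof.* Let $r$ be a large constant. We describe one stage, applied to a formula of size $s'$ with $\nu\ge2rk$ free variables.

Apply Lemma 4 with parameter $r^2$. A cluster with one child cluster computes a function $G(z,h)$ that is monotone in the child's value $h$. Hence it equals $G(z,0)\vee(h\wedge G(z,1))$. The formula is therefore equivalent to a read-once AND/OR combination of $O(1+s'/r^2)$ formulas $F_i$, each of size at most $r^2$.

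For a set $Z$ of variables, let $\sigma(Z)$ be the sum of the minimum formula sizes of the restricted $F_i$, averaged over all assignments outside $Z$. Put each variable in $Z$ independently with probability $1/r$. By shrinkage, $\mathbb E\,\sigma(Z)\le\mu:=c(1+s'/r^2)$ for an absolute constant $c$.

Each summand of $\sigma$ depends on a constant number of these choices. So the method of conditional expectations finds, in polynomial time, a set $Z$ with
$$\frac{\sigma(Z)}{\mu}+\frac{(|Z|-\nu/r)^2}{\nu/r}\le2.$$
Then $\sigma(Z)\le2\mu$, and $|Z|\ge\nu/(2r)$ because $\nu/r\ge8$.

Keep exactly $\lceil\nu/(2r)\rceil$ variables of $Z$ free, and branch on all other variables. In each branch, minimize every restricted $F_i$ by brute force. Use the plain restriction of the formula instead if it is smaller. The average new size is at most $2c(1+s'/r^2)$.

Repeat until fewer than $2rk$ variables are free, and then branch until exactly $k$ remain. Every branch has the same number $j$ of stages, and $(2r)^j>n/(2rk)$. Choose $r$ so that $2c/r^2\le(2r)^{-(2-\eta)}\le1/2$. The final average size is at most $s(2c/r^2)^j+4c$, as required. The recursion has $O(2^{n-k})$ nodes. ∎

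## 5. Evaluating a formula along a diagonal

### 5.1 Counter programs

In this section gates may have unbounded fan-in. A *counter program* acts on an integer $\kappa\ge0$ through three kinds of instruction:

- $\mathrm{Test}(u,\phi)$: if $\kappa=u$ and the leaf $\phi$ is false, add 1.
- $\mathrm{Up}(v)$: if $\kappa\ge v$, add 1.
- $\mathrm{Down}(v)$, for $v\ge1$: if $\kappa\ge v$, subtract 1.

The following is a variant of the known simulation of formulas by monotone branching programs [BLMS]. For a leaf, let $\Pi(\phi,u)=\mathrm{Test}(u,\phi)$. For $G=\bigwedge_iG_i$, let $\Pi(G,u)$ be the concatenation of the $\Pi(G_i,u)$. For $G=\bigvee_iG_i$, let
$$\Pi(G,u)=\mathrm{Up}(u);\ \big[\mathrm{Up}(u+2);\ \Pi(G_i,u+1);\ \mathrm{Down}(u+1)\big]_{i=1,2,\dots};\ \mathrm{Down}(u+2).$$

**Lemma 7.** The program $\Pi(G,u)$ adds 1 to the counter if it starts at $u$ and $G$ is false. Otherwise it returns the counter to its starting value.

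*Proof.* Use induction. Leaves and AND gates are immediate, so consider an OR gate.

A value below $u$ never changes. A value above $u$ is raised by the first instruction, restored by each bracket, and lowered by the last instruction. The value $u$ first becomes $u+1$. A bracket sends $u+1$ to $u$ if $G_i$ is true, and to $u+1$ otherwise. Brackets fix $u$, and the last instruction fixes both $u$ and $u+1$. ∎

Suppose $G$ has depth at most $w$. Started at 0, the program $\Pi(G,0)$ keeps the counter in $[0,2w+1]$ and ends at 0 exactly when $G$ is true. It splits into *segments*, one for each leaf in left-to-right order. Each segment has one Test and at most $6w+1$ instructions.

### 5.2 Assignments as shifts

A *tape* is a sequence $Y_0,Y_1,\ldots\in\{0,1\}^q$. Its coordinates are called *tracks*, and they always include an all-zero and an all-one track.

A *sliding formula* $\Phi$ is an AND/OR formula with leaves $0,\dots,L-1$ from left to right, where leaf $i$ names a track $t_i$. It *holds at shift $e$* if it is true when each leaf $i$ receives the value $Y_{e+i}[t_i]$.

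**Lemma 8.** Fix $0<\eta<1/10$ and $A\ge7$. There is $k_0=\Theta(\log n)$ with $2^{k_0}\ge n^A$ such that the following holds for all $1\le h\le n$ and $k=k_0+h$.

There is a tape with $O(n^\eta)$ tracks and period $T=\Theta(2^k)$. Any De Morgan formula $F$ of size $s\le n^4$ on $k$ variables can be converted, in time $n^{O(1)}$, into a sliding formula that holds at some shift of this tape exactly when $F$ is satisfiable. The sliding formula has depth $O(\log n)$, and its number of leaves is $O(shn^{5\eta})$ and at most $T/2$. The exponent in the time bound does not depend on $A$.

*Proof.* Let $g=\lceil\eta\log n\rceil$, $t=\lceil A/\eta\rceil$ and $k_0=gt$. Choose primes $p_i\in(2^{g+i-1},2^{g+i})$ for $i=1,\dots,t$. Since $t$ is constant, $P=\prod p_i=\Theta(2^{k_0})$.

Split the first $k_0$ variables into $t$ groups of size $g$. An integer $e$ encodes the assignment that gives group $i$ the low $g$ bits of $e\bmod p_i$. By the Chinese remainder theorem, the integers $0\le e<P$ encode all assignments.

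One period of the tape has a *stretch* of $2P$ positions for each $\beta\in\{0,1\}^h$. At offset $j$ of this stretch, the nonconstant tracks contain:

- the truth value of $j\equiv\rho\pmod{p_i}$, for every $i$ and every residue $\rho$;
- the bit $\beta_{j\bmod h}$ and its negation;
- a *guard*, which is true when $j<P$.

Balance $F$, making its size $O(sn^{4\eta})$. Form the AND of a guard leaf, placed first, and the balanced formula. Then replace the literals from left to right.

- A literal from group $i$ is an OR of at most $p_i$ tests of the form $e\equiv\rho\pmod{p_i}$. Such a test, when placed at leaf number $j$, reads the track for the residue $\rho+j$.
- Number the last $h$ variables $0,\dots,h-1$. A literal of variable $v$ becomes the AND of fewer than $h$ constant-true leaves and one final leaf whose number is congruent to $v$ modulo $h$. That leaf reads the $\beta$-track or its negation.

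The result has $O(shn^{5\eta})\le P$ leaves for large $n$. If its guard is true, it starts at an offset $e<P$ of some stretch $\beta$ and stays inside that stretch. It then evaluates $F$ on the assignment encoded by $e$, together with the rotation $(\beta_{(e+v)\bmod h})_v$. Every assignment arises in this way: first choose $e$, then $\beta$. ∎

### 5.3 Sliding formulas as subsequences

An *embedding* of $x$ in $y$ is an occurrence of $x$ as a subsequence of $y$. Its *span* is the number of letters $\mathtt U$ between its first and last matched positions.

Each gap between consecutive letters of $x$ will have a *forbidden letter*, either $\mathtt U$ or $\mathtt V$. An embedding is *legal* if no gap skips over its forbidden letter.

**Lemma 9.** Let $\Phi$ have $L$ leaves and depth at most $w$. Let $Y_0,\dots,Y_{M-1}$ be a tape with $q$ tracks, where $M\ge L$. In time linear in their lengths, we can construct:

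- a string $x$ over $\{\mathtt a,\mathtt b,\mathtt c,\mathtt d\}$ of length $\Theta(qw^3L)$, with no two adjacent letters equal, together with its forbidden letters;
- a string $y$ over $\{\mathtt a,\mathtt b,\mathtt c,\mathtt d,\mathtt U,\mathtt V\}$ of length $\Theta(qw^3M)$, which contains $M$ letters $\mathtt U$ and depends only on the tape and $w$.

They have the following properties.

1. If $\Phi$ holds at a shift in $[0,M-L]$, then $x$ has a legal embedding in $y$.
2. Every legal embedding has span at most $L$.
3. If $x$ has an embedding of span at most $L$, then $\Phi$ holds at a shift in $[0,M-L]$.
4. If $j$ letters are deleted from $x$, every embedding of the remainder has span at least $L-j-2$.

*Proof.* Put $C=6w+3$.

*The string $y$.* A *cell* is one of $\mathtt{ab}$ (blank), $\mathtt{acb}$ (marked), or $\mathtt{adb}$ (origin). An *entry zone* is an origin cell followed by $C$ blank cells.

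Block $j$ consists of an entry zone, the letter $\mathtt U$, then $C^2$ identical *stations*, and the letter $\mathtt V$. For each track $t$, a station contains $C$ marked cells, a *probe* cell, and $C$ more marked cells. The probe is marked if $Y_j[t]=1$ and blank otherwise. A block has $B=\Theta(qw^3)$ cells.

The string $y$ consists of blocks $0,\dots,M-1$ and a final entry zone, which we call block $M$.

*The string $x$.* Consider greedy matching, in which each letter is matched as early as possible. The *pointer* is the cell containing the last matched letter. The string $\mathrm{STEP}=\mathtt{ba}$ advances the pointer by one cell. The letter $\mathrm{SEEK}=\mathtt c$, used directly after a STEP, moves the pointer to the first marked cell at or after its current position.

Let $\mathrm{Inc}(u,t)$ add 1 to $\kappa$ when $\kappa=u$ and track $t$ is zero in the current block. Let Dec subtract 1. For counter values below $C$, we can expand the instructions of $\Pi(\Phi,0)$ as follows.

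- A Test is one Inc.
- $\mathrm{Up}(v)$ consists of Incs on the all-zero track, for $u=C-1,\dots,v$ in that order.
- $\mathrm{Down}(v)$ consists of such Incs for $u=v-1,\dots,0$, followed by Dec.

Each segment now has at most $C^2$ Incs.

We translate segment $i$ into a string $x_i$. The invariant is that the pointer lies $f+\kappa$ cells past the origin of the current block, where the offset $f$ is known when $x_i$ is written. Initially $f=0$, and each STEP increases $f$ by one.

- First write $C+1$ STEPs. These form the *entry* of $x_i$.
- For the $r$-th Inc, say $\mathrm{Inc}(u,t)$, write STEPs until $f+u$ is the offset of the probe for $t$ in station $r$. Then write SEEK. The pointer is within $C$ cells of this probe. So it advances by one if $\kappa=u$ and the probe is blank, and otherwise stays in place.
- For Dec, write nothing and increase $f$ by one.
- Finally, write STEPs until $f=B$.

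Every run of STEPs is nonempty, because $u<C$, each probe has $C$ marked cells on either side, and each Dec directly follows an Inc.

Set $x=\mathtt d\,x_0\cdots x_{L-1}\,\mathtt d$. Forbid $\mathtt V$ in each gap that directly precedes a letter of an entry. Forbid $\mathtt U$ in all other gaps.

The construction has the following property.

> $(*)$ Let $\kappa$ be 0, or a value that the counter can have before segment $i$. Match $x_i$ greedily, starting $\kappa$ cells past the origin of block $j<M$. The pointer ends $\kappa'$ cells past the origin of block $j+1$, where $\kappa'\in[0,C)$ is the result of running segment $i$ on $Y_j$.

The choice of $C$ keeps the counter below $C$ in both cases. Note also that no $x_i$ can be embedded after the first letter of block $M$.

*Property 1.* Suppose $\Phi$ holds at $e$. Match greedily from the $\mathtt d$ of block $e$. By $(*)$ and Lemma 7, the pointer ends at the origin of block $e+L$, where the last $\mathtt d$ is matched. Entries cross no $\mathtt V$, and the other parts cross no $\mathtt U$. So the embedding is legal.

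*Property 2.* The letters $\mathtt U$ and $\mathtt V$ alternate in $y$. In a legal embedding, each of the $L$ entries therefore crosses at most one $\mathtt U$. Nothing else crosses one.

*Property 3.* Let the embedding start at the $\mathtt d$ of block $e$. The greedy embedding from this letter is nowhere later, so $(*)$ gives $e+L\le M$. If $\Phi$ fails at $e$, the pointer after $x_{L-1}$ is past the origin of block $e+L$. The last $\mathtt d$ then lies in a later block, and the span exceeds $L$.

*Property 4.* At least $L-j$ of the strings $x_i$ are intact. Suppose the matched letter preceding an intact $x_i$ lies in block $b$. Comparing with greedy matching from $\kappa=0$ in $(*)$, we see that $x_i$ ends in block $b+1$ or later. At most one intact $x_i$ has no preceding letter. So the block numbers of the first and last matched letters differ by at least $L-j-1$, and at least $L-j-2$ whole blocks lie between them. ∎

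## 6. The reductions

Let $\Phi_1,\Phi_2,\dots$ be sliding formulas of depth at most $w$, each with $L$ leaves, on a common tape of length $M$. Call $\Phi_i$ *good* if it holds at a shift in $[0,M-L]$. Lemma 9 gives strings $x^{(i)}$ and a common string $y$. We now express the question whether some $\Phi_i$ is good.

### 6.1 LCS, edit distance and approximate matching

We use end padding in the manner of [ABV, BK]. A hat means that every letter among $\mathtt a,\mathtt b,\mathtt c,\mathtt d$ is repeated four times. With $D=\max_i|\hat x^{(i)}|$, define
$$X_i=\mathtt U^M\,\hat x^{(i)}\,\mathtt U^M\,\mathtt e^{D-|\hat x^{(i)}|},\qquad Q=\mathtt f^M\,\hat y\,\mathtt f^M\,\mathtt e^D,\qquad\rho=D+M-L.$$

**Lemma 10.** The following are equivalent: $\Phi_i$ is good; $\mathrm{LCS}(X_i,Q)\ge\rho$; and $\mathrm{ED}(X_i,Q)\le|Q|-\rho$.

*Proof.* Suppose $\Phi_i$ is good. Take an embedding of $x^{(i)}$ of span at most $L$. Match all of $\hat x^{(i)}$ accordingly, together with every $\mathtt U$ of $y$ outside the embedding and every $\mathtt e$ of $X_i$. This gives at least $\rho$ matches.

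The only unmatched letters of $X_i$ are $\mathtt U$'s, which we may take to be outermost in their runs. Substitute them for $\mathtt f$'s and insert the remaining letters of $Q$. The cost is at most $|Q|-\rho$.

Now suppose $\Phi_i$ is not good. By the weighted LCS fact, we may work with the unrepeated strings and weight 4. A common subsequence that omits $j$ letters of $x^{(i)}$, and embeds the rest with span $\sigma$, has weight at most $D-4j+M-\sigma$.

If $j=0$, then $\sigma>L$ by property 3, and the weight is below $\rho$. If $j\ge1$, property 4 bounds the weight by $\rho-3j+2<\rho$. Finally, $\mathrm{ED}(X_i,Q)\ge|Q|-\mathrm{LCS}(X_i,Q)$ always holds. ∎

This handles problem (c). For (b), let $R=|Q|$ and $\theta=R-\rho<R$. Take the pattern $\mathtt g^RQ\mathtt g^R$. The text is the concatenation of the strings $\mathtt g^RX_i\mathtt g^R\mathtt h^R$.

A good $\Phi_i$ clearly gives a match. Conversely, a substring within distance $\theta$ of the pattern has fewer than $R$ letters $\mathtt h$ and more than $R$ letters $\mathtt g$. So it contains one whole $X_i$ and no part of another. Erasing $\mathtt g$ and $\mathtt h$ from both strings cannot increase their edit distance. Hence $\mathrm{ED}(X_i,Q)\le\theta$, and $\Phi_i$ is good.

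### 6.2 Discrete Fréchet distance

A traversal of two curves starts at their first vertices, advances on one or both curves in each step, and ends at their last vertices. The distance is at most $\theta$ if some traversal pairs only *close* vertices, meaning vertices at distance at most $\theta$.

We use gate vertices as in [Br]. The second curve is $\Omega\,G_1\,y\,G_2\,\Omega$, with one point for each symbol. The first curve has the following types of vertices. All are close to $\Omega$, and the table lists the other points to which they are close.

| Type | Close to |
|---|---|
| letter vertex | its own letter only |
| gap vertex | $\mathtt a,\mathtt b,\mathtt c,\mathtt d$, and whichever of $\mathtt U,\mathtt V$ is not forbidden |
| start vertex | everything except $G_2$ |
| end vertex | everything except $G_1$ |

For each $i$ in turn, the first curve has a start vertex, the alternating letter and gap vertices of $x^{(i)}$, and an end vertex.

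Suppose $x^{(i)}$ has a legal embedding. Wait at the first $\Omega$ until the $i$-th start vertex is reached. Walk along the second curve to the first matched letter. Follow the embedding, advancing through $y$ while at gap vertices. At the end vertex, walk to the last $\Omega$, and then finish the first curve. This traversal pairs only close vertices.

Conversely, take any traversal that pairs only close vertices. It pairs $G_1$ with some start vertex, say the $i$-th, and $G_2$ with a later end vertex. So all letter vertices of $x^{(i)}$ are paired with positions of $y$. Choose one partner for each. These positions strictly increase, since adjacent letters of $x^{(i)}$ differ. A position between two consecutive partners is paired with one of those two letter vertices or with the gap vertex between them. It therefore does not carry the forbidden letter. The embedding is legal, so $\Phi_i$ is good.

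It remains to realize the table in the plane, with coordinates $(\xi,\zeta)$. Place the four letters at $(t,-t^2)$ for $t=-3,-1,1,3$, and set
$$\mathtt U=(-1,-20),\quad\mathtt V=(1,-20),\quad G_1=(-1,-23),\quad G_2=(1,-23).$$
The sets in the table are cut out by the open half-planes
$$\zeta+2t\xi>t^2-1,\qquad\zeta\pm\xi>-20,\qquad\zeta\pm\xi>-23,$$
and no point lies on a boundary line.

Stretch the horizontal axis by a factor of 10, so that all inward normals are within $45^\circ$ of vertical. Replace each half-plane by the disk of radius $\theta$ inside it that touches its boundary on the vertical axis. For a large constant $\theta$, the disks cut out the same sets and all contain $\Omega=(0,\theta)$. Their centres are the vertices of the first curve. All inequalities are strict, so the coordinates can be made rational.

### 6.3 Regular expressions

A legal embedding of $x$ in $y$ is the same as a substring match of the following expression: list the letters of $x$, and put in each gap the starred union of the non-forbidden letters. This suffices for Theorem 3.

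For Theorem 2 the formulas must be in the text, so we use a direct construction. Let $F_1,F_2,\dots$ be formulas of depth at most $w$ on $k$ variables. Their counter programs use $O(wk)$ different instructions. Encode these by binary words of equal length. The text is
$$\#\,\Pi(F_1,0)\,\#\,\Pi(F_2,0)\,\#\cdots\#.$$

Fix an assignment $z$. Let $A_j^0$, $A_j^+$ and $A_j^-$ be the unions of the instructions that, under $z$, change the counter value $j$ by $0$, $+1$ and $-1$. Define
$$E_{2w+1}^z=(A_{2w+1}^0)^*,\qquad E_j^z=\big(A_j^0\mid A_j^+\,E_{j+1}^z\,A_{j+1}^-\big)^*.$$
By downward induction, $E_j^z$ matches exactly the programs that take $j$ to $j$ while staying in $[j,2w+1]$.

The pattern is the union of all $E_0^z$, enclosed between two letters $\#$. It has size $O(2^kw^2k\log(wk))$. By Lemma 7, it matches a substring exactly when some $F_i$ is satisfiable.

## 7. Consequences for satisfiability

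**Proposition 11.** Suppose one of (a)–(d) admits exponent $\lambda$. For all constants $\eta,A>0$ there is $k=\Theta(\log n)$, with $2^k\ge n^A$, for which the following holds. Given $2^{\Theta(n)}$ De Morgan formulas on $k$ variables, each of size at most $n^4$ and of total size $S$, we can decide whether one of them is satisfiable in $O(2^kS\,n^{\eta-\lambda})$ long steps.

*Proof.* Apply Lemma 8 with $h=1$. Each resulting sliding formula has at most $T/2$ leaves. Pack them greedily into ORs with exactly $L=T$ leaves, padding with constant-false leaves. All but one of these ORs are at least half full.

Take $M=2T$. Every packed formula is then tried at every shift modulo $T$. So some OR is good exactly when some input formula is satisfiable.

For (b)–(d), apply Sections 6.1 and 6.2. For (a), balance the input formulas and apply Section 6.3 directly. In every case
$$N\le Sn^{O(\eta)},\qquad m\le2^kn^{O(\eta)},\qquad\log N=\Theta(n),$$
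with absolute constants in the exponents $O(\eta)$.

The main term of the running time is $2^kSn^{O(\eta)-\lambda}$. The construction and the additive term cost $Sn^{O(1)}$, with an exponent independent of $A$. Increase $A$ until these costs are negligible, and rescale $\eta$. ∎

**Proof of Theorem 2, part 1.** Apply Lemma 6 with the $k$ of Proposition 11. For large $A$, its running time is $O(2^n/n)$. It produces formulas of total size $S\le2^{n-k}n^{1+\delta+\eta+o(1)}$.

Apply Proposition 11 with $\lambda=2+\varepsilon$, charging $n^{1+o(1)}$ per long step. The time is at most
$$2^k\cdot2^{n-k}n^{1+\delta+\eta+o(1)}\cdot n^{\eta-2-\varepsilon}\cdot n^{1+o(1)}=2^nn^{\delta+2\eta-\varepsilon+o(1)}.$$
Since $\varepsilon=3\delta$, this is $O(2^n/n^\delta)$ for small $\eta$. ∎

With $\lambda=2$, the same calculation beats exhaustive search for formulas of size $n^{3-\Omega(1)}$. Thus the Masek–Paterson algorithm, applied through our reduction, recovers exactly the known cubic threshold.

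**Proof of Theorem 3, except for the formula lower bound.** Use Lemma 8, choosing $h$ so that $2^{2k}=\Theta(2^nsn^{1+5\eta})$. For each assignment to the first $n-k$ variables, convert the restricted formula into a sliding formula. Let $\Phi$ be the OR of all of these.

This formula has $L=O(2^{n-k}sn^{1+5\eta})=O(2^k)$ leaves. With $M=L+T=O(2^k)$, it is good exactly when the original formula is satisfiable. Apply Lemma 9 and Section 6 to the single formula $\Phi$. The total length is $O(2^kn^\eta\log^3n)$, which is the claimed bound after rescaling $\eta$.

For $s=O(n^{3+\delta})$, an $O(N^2/\log^\lambda N)$ algorithm therefore decides satisfiability in
$$O\big(2^nn^{4+\delta+2\eta-\lambda}\big)\tag{1}$$
long steps. Take $\lambda=5+\varepsilon$ and multiply by $n^{1+o(1)}$. ∎

## 8. Formula lower bounds

We follow Williams's method [W], but must account for every factor of $n$. The next lemma is the standard verification of RAM computations by sorting and routing [GS, BCGT], in the form we need.

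A *constraint* on functions $W_g:\{0,1\}^t\to\{0,1\}$ consists of a subcube and a constant-width clause. The literals of the clause have the form $W_g(\tau\oplus e)$ or its negation, where $g$ and $e$ are fixed for each literal. The constraint is satisfied if the clause holds for every $\tau$ in the subcube.

**Lemma 12.** Fix a nondeterministic RAM with $O(t)$-bit words that runs for at most $2^t$ steps on an $O(t)$-bit input. In time $t^{O(1)}$ we can construct $t^{2+o(1)}$ constraints that are simultaneously satisfiable exactly when the RAM accepts.

*Proof.* We may assume that the input starts in a constant number of registers and that memory starts at zero. We may also assume that a register counts the steps, and that there are exactly $2^t$ steps, each accessing one memory cell.

Use $O(t)$ functions to describe the registers and nondeterministic choices at time $\tau$, together with the access record (address, time, old value, new value). Checking a step takes a circuit of size $t^{1+o(1)}$. We express it with one function and $O(1)$ constraints per gate.

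The check also needs data at time $\tau+1$. For each possible number of trailing ones in $\tau$, the map $\tau\mapsto\tau+1$ is an XOR with a fixed mask on a subcube. So $O(t)$ bits can be copied from $\tau+1$ to $\tau$ using $O(t^2)$ constraints. The initial and accepting conditions use one-point subcubes.

To check memory, route the records through a Beneš network, which can realize every permutation. It has $2t-1$ layers, each of which optionally swaps records along one coordinate of the cube. A layer needs $O(t)$ functions and constraints, including a switch bit that must agree at the two ends of each edge.

Require the output records to be sorted by (address, time). Require each old value to equal the new value of the preceding record if that record has the same address, and to be zero otherwise. These conditions involve consecutive records and are expressed as above. ∎

**Proof of Theorem 2, part 2.** Suppose that one of (a)–(d) admits exponent $3+\varepsilon$, and that every language in $\mathsf{E^{NP}}$ has formulas of size $O(n^{3+\delta})$. Let $\mathcal N(a)$ be the class of languages accepted by nondeterministic RAMs with $O(n)$-bit words in $O(2^n/n^a)$ steps. We show that
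$$\mathcal N(a)\subseteq\mathcal N(a+\delta)\quad\text{for every }a\ge0.\tag{2}$$

Fix a machine for a language in $\mathcal N(a)$, with time bound $2^t=\Theta(2^n/n^a)$. For an accepted input $x$, let $(W_g^x)_g$ be the lexicographically first solution to the constraints of Lemma 12. For other inputs, let these functions be zero. They can be computed in time $2^{O(n)}$ with an NP oracle.

Take $k$ from Proposition 11. Following Andreev [An], consider the function
$$(x,g,\tau',u_1,\dots,u_k)\longmapsto W_g^x(\tau',\oplus u_1,\dots,\oplus u_k).$$
Here $\tau'$ has $t-k$ bits, each $u_i$ has $\lfloor n/k\rfloor$ bits, and $\oplus u_i$ is its parity. This defines a language in $\mathsf{E^{NP}}$ with inputs of length $\Theta(n)$. So it has formulas of size $O(n^{3+\delta})$.

Fix $x$, $g$ and $\tau'$, and apply shrinkage with $p=k^2/n$. With probability $1-o(1)$, every $u_i$ retains a free variable. By Markov's inequality, some such restriction has formula size $O(k^4n^{1+\delta})$. Fix all but one free variable of each $u_i$, and negate variables as needed. This shows that every function
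$$z\longmapsto W_g^x(\tau',z),\qquad z\in\{0,1\}^k,$$
has a formula of size $n^{1+\delta+o(1)}$.

The faster machine guesses all these formulas. For each constraint and each $\tau'$, it builds a formula in $z$ stating that the constraint is violated at $(\tau',z)$. This is an AND of at most $k$ literals and a constant number of guessed formulas or their negations. The high part of each XOR mask selects a guessed formula, and the low part negates some of its variables. Guessing and building take $2^{t-k}n^{O(1)}$ steps, which is negligible for large $A$.

The resulting formulas have total size at most $2^{t-k}n^{3+\delta+o(1)}$. The machine accepts if all are unsatisfiable. By Proposition 11, this test takes
$$2^tn^{\delta+\eta-\varepsilon+o(1)}=O(2^t/n^\delta)$$
long steps. Any accepted guess describes a solution to the constraints, and an accepted guess exists whenever $x$ is in the language. This proves (2).

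Iterating (2) a constant number of times gives $\mathsf{NTIME}(2^n)\subseteq\mathcal N(0)\subseteq\mathcal N(a)$ for every constant $a$. Nondeterministic Turing machines simulate these RAMs with an overhead that is a fixed polynomial in $n$ [GS]. Hence $\mathsf{NTIME}(2^n)\subseteq\mathsf{NTIME}(2^n/n)$, contradicting the nondeterministic time hierarchy theorem [Z]. ∎

**End of the proof of Theorem 3.** Use the same argument, but guess one formula of size $O(n^{3+\delta})$ for each whole function $W_g^x$. Each of the $n^{2+o(1)}$ constraints becomes one satisfiability instance on $t$ variables. By (1) with $\lambda=6+\varepsilon$, all of them can be checked in $2^tn^{\delta+2\eta-\varepsilon+o(1)}$ long steps. This again gives (2), and the same contradiction. ∎
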